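\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Failure of the compressible inviscid limit]{Tollmien--Schlichting waves and the failure of the compressible inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gu\`es, M\'etivier, Williams and Zumbrun justified the inviscid limit of the compressible Navier--Stokes system with Dirichlet outflow data when the boundary layer is spectrally stable. We prove that without this hypothesis the limit can fail in the interior of the fluid. For weak suction and small Mach number, we construct unforced solutions whose initial data converge in $L^2$ to a constant Euler flow, and which converge to a shock wave leaving the wall. Every sufficiently small shock strength occurs, so one smooth Euler datum has a continuum of inviscid limits. The cause is a nonlinear Tollmien--Schlichting wave, which changes the boundary condition seen by the outer flow. It is obtained by matching a slow mode with a fast mode. The exact solutions are then built by a gluing argument that needs no stability of the wave or of the shock.
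\end{abstract}

\maketitle

\section{Introduction}

This paper is about the vanishing viscosity limit for a gas flowing along a wall with suction. On $\Omega=\T\times\R_+$, $\T=\R/2\pi\mathbb Z$, consider the compressible Navier--Stokes system (CNS)
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\rho+\dv(\rho u)=0,\\
&\rho(\pa_tu+u\cdot\na u)+\na P(\rho)=\nu(\Delta u+\la\na\dv u),\\
&u|_{y=0}=(0,-V).
\end{aligned}\right.
\end{equation}
Here $P(\rho)=\rho^\gamma/(\gamma m^2)$ with $\gamma>1$, and $\la\ge0$. The suction speed $V>0$ and the Mach number $m>0$ do not depend on $\nu$. We write $W=(\rho,u_1,u_2)$. The constant state
\[
W_+=(1,1,-V)
\]
solves the Euler system with the boundary condition
\begin{equation}\label{res}
u_2|_{y=0}=-V.
\end{equation}
It is the limit as $\nu\to0$ of the asymptotic suction layer
\[
W^\nu_{lam}=(1,\,1-e^{-Vy/\nu},\,-V),
\]
which is an exact solution of \eqref{NS}. The inviscid limit problem, in the form made classical by Kato \cite{Ka}, asks whether viscous solutions converge in $L^2$ to a smooth Euler solution whenever their initial data do.

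For incompressible fluids and impermeable walls this is a long-standing open problem. For incompressible fluids with normal suction, Temam and Wang \cite{TW} justified a boundary layer expansion; see also \cite{MWW}. For general outflow data, Yang, Martinez, Mazzucato and Vasseur \cite{YMMV} bounded the squared $L^2$ distance to the Euler solution, in the limit, by a multiple of the elapsed time.

For \eqref{NS} the wall is noncharacteristic. The theory of such boundaries goes back to Gisclon and Serre \cite{GS}, Grenier and Gu\`es \cite{GG}, and M\'etivier and Zumbrun \cite{MZ}. Its principle is that the Euler solution must take boundary values among the end states of planar layer profiles. For subsonic outflow this \emph{residual boundary condition} is \eqref{res}. Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} proved convergence to the residual problem for the CNS system under a uniform Evans condition, which they verified for layers of small amplitude. Nguyen and Zumbrun \cite{NZ} proved long-time stability under the same condition, and stressed that the layers relevant to flight have large tangential amplitude. In one space dimension, Meng and Vasseur \cite{MV} recently showed that small BV Euler solutions with outflow are stable in the class of inviscid limits.

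Large layers can be unstable \cite{SZ}, and instability can destroy boundary layer expansions in $L^\infty$ \cite{Gr,DG,GN}. These effects take place in a region that shrinks with $\nu$, so they are compatible with convergence in $L^2$. To our knowledge, it has remained open whether the $L^2$ limit for \eqref{NS} holds for layers of arbitrary amplitude. We show that it does not.

The counterexample is driven by Tollmien--Schlichting (T-S) waves. These were constructed rigorously by Grenier, Guo and Nguyen \cite{GGN} for incompressible fluids, by Yang and Zhang \cite{YZ} for $m<1/\sqrt3$, and by Masmoudi, Wang, Wu and Zhang \cite{MWWZ} for all $m<1$. We follow the strategy of \cite{MWWZ}: find a slow and a fast mode of an incompressible-type problem, match them at the wall, and then restore compressibility. Neutral modes and bifurcating waves over impermeable walls are studied in \cite{CWZ,BGI,LWZ,KN}. For the suction profile, formal and numerical studies go back to \cite{HR,Ho}.

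To state the result, let $s>0$, and define $\rho_->1$ and $\sigma$ by
\begin{equation}\label{RH}
s^2=\big(P(\rho_-)-P(1)\big)\Big(1-\frac1{\rho_-}\Big),\qquad \sigma=-V+\frac{s\rho_-}{\rho_--1}.
\end{equation}
Then $\sigma\to m^{-1}-V$ as $s\to0$, and
\[
W^{s}(t,y)=\begin{cases}W_-:=(\rho_-,1,-V+s),&y<\sigma t,\\ W_+,&y>\sigma t,\end{cases}
\]
is a Lax shock of the Euler system. Note that $W^s(0)=W_+$ in $\Omega$. By a strong solution of \eqref{NS} we mean one with $W-W_+\in C([0,T];H^2(\Omega))$ and $\inf\rho>0$.

\begin{theorem}\label{main}
Let $\gamma>1$ and $\la\ge0$. There is $V_0>0$ such that the following holds for $0<V<V_0$, $0<m<m_0(V)$ and $0<s<s_0(V,m)$. There exist $\nu_n\to0$, $T_n\to\infty$ and strong solutions $W^n$ of \eqref{NS} with $\nu=\nu_n$ on $[0,T_n]$ such that, for every $2\le p<\infty$,
\begin{equation}\label{conv}
\|W^n(0)-W_+\|_{L^p(\Omega)}\to0,\qquad
\sup_{0\le t\le T_n}\|W^n(t)-W^s(t)\|_{L^p(\Omega)}\to0 .
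\end{equation}
In addition, $\|W^n-W_{lam}^{\nu_n}\|_{L^\infty}\le C\sqrt s$ with $C$ independent of $n$ and $s$.
\end{theorem}

Several comments are in order.
\begin{enumerate}
\item For every $t>0$,
\[
\|W^n(t)-W_+\|_{L^2}^2\to2\pi\sigma t\,|W_--W_+|^2>0 .
\]
Thus the inviscid limit fails at once, with no force and with constant boundary data. Varying $s$ gives a continuum of limits from the same datum.
\item The limit has $u_2|_{y=0}=-V+s$. Planar profiles therefore do not determine the boundary condition of the inviscid problem.
\item The phenomenon needs two dimensions. For solutions independent of $x$, the relative energy of $(\rho,u_2)$ with respect to $(1,-V)$ is non-increasing, so no shock can appear. The theorem extends to three dimensions by adding an inactive variable.
\item The data converge in the energy norm, as in \cite{Ka,YMMV}. We do not claim that $W^n(0)-W^{\nu_n}_{lam}\to0$ in $L^\infty$. The mechanism uses both suction and compressibility, and it does not decide the incompressible or the impermeable problem.
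\end{enumerate}

\section{Sketch of the proof}

We look for a boundary layer whose end state is $W_-$. Put $V_-=V-s$, and measure density, velocity and length in the units $\rho_-$, $V_-$ and $\nu/(\rho_-V_-)$. A wave travelling along the wall with physical speed $c$ is, in its own frame, a solution of
\begin{equation}\label{steady}
\dv(\rho u)=0,\qquad \rho u\cdot\na u+\na\frac{\rho^\gamma}{\gamma\e}=\Delta u+\la\na\dv u,
\end{equation}
with
\begin{equation}\label{bc}
u|_{y=0}=(-Rc,-1-d),\qquad (\rho,u)|_{y=\infty}=(1,R(1-c),-1).
\end{equation}
The parameters are
\begin{equation}\label{par}
R=1/V_-,\qquad \e=m^2V_-^2\rho_-^{1-\gamma},\qquad d=s/V_- .
\end{equation}
For $d=0$ there is the planar solution
\[
\rho=1,\qquad u=u_0:=(R(U-c),-1),\qquad U(y)=1-e^{-y}.
\]
We need solutions with $d>0$. The reason to expect them is as follows. If $\e$ is small, the mean pressure on the wall is nearly the pressure at infinity. The density is a strictly concave function of the pressure. An oscillating wall pressure therefore lowers the mean density on the wall, and with it the mass flux through the wall.

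In Section 3 we study the Orr--Sommerfeld equation for $u_0$ at large $R$. Matching the slow and fast modes gives a dispersion function $D(\al,c)$ of nonzero degree near the upper neutral branch. We also show that the higher harmonics are not resonant, and that a neutral mode has nonzero wall pressure. Section 4 transfers these facts to the linearized CNS system with small $\e$.

In Section 5 we solve \eqref{steady}--\eqref{bc}. The continuity equation loses one derivative, and we remove this loss by using the streamlines as coordinate lines. The exact formula \eqref{defect} then shows that a wave of amplitude $a$ has $d\sim a^2$.

In Sections 6 and 7 we set $\nu=1$ and put a viscous shock at a large distance $\Lambda$ from this layer. The error is exponentially small in $\Lambda$, and it must be removed up to time $K\Lambda$ for arbitrarily large $K$. Since the initial data are ours to choose, we can invert the linearized operators with growth $e^{\beta t}$, $\beta\ll1/K$, even if they have unstable eigenvalues.

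Throughout, $\|\cdot\|$ is the $L^2$ norm, and $\theta_0$ is a positive constant that may change from line to line.

\section{The Orr--Sommerfeld equation}

An incompressible perturbation $(\phi',-\ii k\phi)e^{\ii kx}$ of $u_0$ satisfies
\begin{equation}\label{OS}
Airy[\om]+e^{-y}\phi=0,\qquad \om=\phi''-k^2\phi,
\end{equation}
where
\[
Airy[\om]=(U-c)\om+\ii\kappa(\om''+\om'-k^2\om),\qquad \kappa=(kR)^{-1}.
\]
In this section $R$ is large, $\al\le k\le R$, and $(\al,c)$ belongs to
\[
Q=\big\{(\al,c)\in\R^2:\ R^{-2/11}\le\al\le R^{-1/7},\ \tfrac34\al\le c\le\tfrac54\al\big\}.
\]
Constants are absolute, and $o(1)$ is uniform as $R\to\infty$. Let $L=\log R$ and $\delta=\kappa^{1/3}$, and define $y_c$ by $U(y_c)=c$. Then $y_c\sim c$ and $\delta\lesssim R^{-1/11}c$.

\subsection{Non-homogeneous equation}
Let $G=G_k$ be the Dirichlet Green operator of $-\pa_y^2+k^2$ on $\R_+$. Its kernel is positive and at most $\min(y,z)$, which is the kernel of $G_0$. The sine transform shows that $G_k\le G_0$ as quadratic forms. On
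\[
H=\{\om:\ e^{y/2}\om,\ e^{y/2}\om'\in L^2,\ \om(0)=0\}
\]
define the symmetric bilinear form
\[
B(\om,\chi)=\int e^y(U-c)\om\chi-\int\chi\, G\om-\ii\kappa\int e^y(\om'\chi'+k^2\om\chi).
\]
It is the weak form of $e^yAiry[\om]-G\om$. We have
\[
-\im B(\om,\bar\om)=\mathcal E(\om):=\kappa\int e^y(|\om'|^2+k^2|\om|^2).
\]
By the Lax--Milgram lemma, $B(\om,\cdot)=F$ has a unique solution for every $F\in H'$, and it depends continuously on $(k,c)$. Set
\[
N(\om)^2=\int e^y(|U-c|+\delta)|\om|^2+\mathcal E(\om),
\]
and let $N^*$ be the dual norm. By the Cauchy--Schwarz inequality,
\begin{equation}\label{L1}
\|\om\|_{L^1}\lesssim L^{1/2}N(\om),\qquad \|\om\|_{L^\infty}\lesssim\delta^{-1}N(\om).
\end{equation}

We first estimate Arnold's energy--Casimir form for this profile,
\[
\mathsf A_k(\om)=\int h|\om|^2-\int\bar\om\, G_k\om,\qquad h=e^y-1 .
\]

\begin{lemma}\label{arnold}
For $k\ge0$,
\[
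\mathsf A_k(\om)\ge\frac{2k}{1+2k}\int h|\om|^2,\qquad
\mathsf A_k(\om)\ge\theta_0\int h|\om|^2-C\Big|\int U\om\Big|^2 .
\]
\end{lemma}

\begin{proof}
For $\zeta_0=e^{-(1+k)y}$, differentiation gives
\begin{equation}\label{ground}
G_k\zeta_0=\frac{Ue^{-ky}}{1+2k}=\frac{h\zeta_0}{1+2k}.
\end{equation}
The self-adjoint operator $h^{-1/2}G_kh^{-1/2}$ has a positive kernel. It is Hilbert--Schmidt because $\min(y,z)^2\le yz$. By the Perron--Frobenius theorem, the positive eigenfunction $h^{1/2}\zeta_0$ belongs to its largest eigenvalue, which is simple. This gives the first inequality. The spectral gap at $k=0$ and the inequality $\mathsf A_k\ge\mathsf A_0$ give the second.
\end{proof}

\begin{lemma}\label{resolvent}
Let $\om\in H$ and $F=B(\om,\cdot)$. Then
\[
N(\om)\lesssim N^*(F)+\Big|\int U\om\Big|.
\]
If $k\ge c^{1/3}$, then also $N(\om)\lesssim c^{-2/3}N^*(F)$.
\end{lemma}

\begin{proof}
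Write $N=N(\om)$ and $N^*=N^*(F)$, so that $\mathcal E(\om)\le N^*N$. As in \cite{CLWZ}, we use the multiplier
\[
\varrho(y)=\max\big(-1,\min((y-y_c)/\delta,1)\big).
\]
Since $\kappa=\delta^3$, we have $N(\varrho\om)\lesssim N$. Let $I=\int e^y\varrho(U-c)|\om|^2$, whose integrand is nonnegative. The Poincar\'e inequality on $|y-y_c|<2\delta$ gives $N^2\lesssim I+\mathcal E(\om)$. Moreover,
\[
\re B(\om,\varrho\bar\om)=I-\re\int\varrho\bar\om\, G\om+O\big(\mathcal E(\om)^{1/2}N\big).
\]
Let $\om_o=\om\mathbf 1_{y>\sqrt c}$, and let $I_{in}$ be the part of $I$ over $y<\sqrt c$. Then
\[
I=I_{in}+\int h|\om_o|^2+O(\sqrt c\,N^2).
\]
The kernel of $G$ is at most $\sqrt c$ unless both variables exceed $\sqrt c$. Hence, by \eqref{L1},
\[
\int\varrho\bar\om\,G\om=\int\bar\om_oG\om_o+O(\sqrt c\,LN^2).
\]
It follows that
\[
I_{in}+\mathsf A_k(\om_o)\lesssim N^*N+(N^*)^{1/2}N^{3/2}+\sqrt c\,LN^2 .
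\]
Now apply the second inequality of Lemma \ref{arnold}, together with $|\int U(\om-\om_o)|\lesssim(cL)^{1/2}N$. Since $\sqrt c\,L=o(1)$, the first claim follows. If $k\ge c^{1/3}$, the first inequality of Lemma \ref{arnold} bounds $c^{1/3}N^2$ by the same right-hand side. Since $\sqrt c\,L=o(c^{1/3})$, the second claim follows.
\end{proof}

\subsection{The slow mode}
Define $S\in H$ by $B(S,\chi)=\int e^{-ky}\chi$ for all $\chi\in H$. Then
\[
\phi_s=e^{-ky}+GS
\]
solves \eqref{OS} with $\om=-S$. Put $\ell=\int e^{-ky}S=(GS)'(0)$. Taking $\chi=\bar S$ gives
\begin{equation}\label{iml}
\im\ell=\mathcal E(S)>0.
\end{equation}

\begin{proposition}\label{slow}
If $2\al\le k\le R$, then $|\ell|\le\|S\|_{L^1}\lesssim c^{-1}$. If $k=\al$, then
\[
1/\ell=\al-c+O(L\al^2),\qquad \al^2\lesssim-\im(1/\ell)\lesssim L\al^2 .
\]
\end{proposition}

\begin{proof}
\textbf{Case 1. $k\ge c^{1/3}$.} Lemma \ref{resolvent} and \eqref{L1} give $\|S\|_{L^1}\lesssim Lc^{-2/3}\lesssim c^{-1}$.

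\smallskip
\noindent\textbf{Case 2. $k\le c^{1/3}$.} Let $\zeta=\zeta_0\min(y/\delta,1)$. By \eqref{ground},
\[
g:=e^y(U-c)\zeta_0-G\zeta_0=e^{-ky}\Big(\frac{2kU}{1+2k}-c\Big),
\]
so $|g|\lesssim k$ and $\int g\zeta_0=k-c+O(k^2)$. The function $\zeta-\zeta_0$ is bounded and supported in $[0,\delta]$, where $|U-c|\le c$. Also $|G(\zeta-\zeta_0)|\le\delta^2$ and $\mathcal E(\zeta)\lesssim\delta^2$. Therefore
\[
N(\zeta)\lesssim1,\qquad N^*(B(\zeta,\cdot))\lesssim kL^{1/2},\qquad B(\zeta,\zeta)=k-c+O(k^2).
\]
Write $S=\tau\zeta+S_1$ with $\int US_1=0$. Lemma \ref{resolvent} gives $N(S_1)\lesssim L^{1/2}(1+k|\tau|)$. Since $B(S,\zeta)=\int e^{-ky}\zeta=1+O(k)$, we get
\[
\tau\big(k-c+O(Lk^2)\big)=1+O(Lk).
\]
Here $Lk=o(1)$. Thus $|\tau|\gtrsim1/k$, and
\begin{equation}\label{tau}
1/\tau=k-c+O(Lk^2),\qquad N(S_1)\lesssim L^{1/2}k|\tau|,\qquad \|S_1\|_{L^1}\lesssim Lk|\tau|.
\end{equation}
In particular, $\ell=\tau(1+O(Lk))$ and $N(S)+\|S\|_{L^1}\lesssim|\tau|$. If $k\ge2\al$, then $k-c\ge3k/8$, so $|\tau|\lesssim1/c$.

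Now let $k=\al$. The expansion of $1/\ell$ follows from \eqref{tau}. So does the bound $\mathcal E(S)\lesssim L\al^2|\tau|^2$. In view of \eqref{iml}, it remains to prove $\mathcal E(S)\gtrsim\al^2|\tau|^2$.

For $|y-y_c|\le\delta$, \eqref{ground} and \eqref{tau} give
\[
e^{-\al y}=\tau(\al-c+o(\al)),\qquad G\zeta=c+o(\al),\qquad |GS_1|\le y\|S_1\|_{L^1}=o(\al|\tau|).
\]
Hence $\phi_s=\tau\al(1+o(1))$ there. Take $\chi=e^{-y}(1-|y-y_c|/\delta)_+$ in the identity
\[
\int\phi_s\chi=\int e^y(U-c)S\chi-\ii\kappa\int e^y(S'\chi'+\al^2S\chi).
\]
By symmetry about $y_c$, $\int e^y(U-c)\chi=O(\delta^3)$. On the support of $\chi$ we have $|S-S(y_c)|\le\delta^{1/2}\|S'\|$. Using \eqref{L1}, we obtain
\[
\al\delta|\tau|\lesssim\delta^3\|S\|_{L^\infty}+\delta^{5/2}\|S'\|\lesssim\delta^2|\tau|+\delta\,\mathcal E(S)^{1/2}.
\]
Since $\delta=o(\al)$, this is the required bound.
\end{proof}

\subsection{The fast mode and the dispersion relation}
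Let
\[
\mu=\tfrac12+\big(\tfrac14+k^2-\ii c/\kappa\big)^{1/2},
\]
with the principal square root. Then $\ii\kappa(\mu^2-\mu-k^2)=c$, and
\begin{equation}\label{mu}
\re\mu\ge\frac{|\mu|}{\sqrt2},\qquad |\mu|\ge k,\qquad \kappa|\mu|^2\ge c,\qquad c^{3/2}|\mu|\gtrsim\al^{5/2}R^{1/2}\ge R^{1/22}.
\end{equation}
The vorticity of the approximate fast mode is
\[
f=(1+p)e^{-\mu y},\qquad p(y)=\frac1{\ii\kappa(2\mu-1)}\Big(\frac{y^2}2+\frac y{2\mu-1}\Big).
\]
Since $\ii\kappa(p''-(2\mu-1)p')=-y$, we have $Airy[f]=(U-y+Up)e^{-\mu y}$. By \eqref{mu},
\begin{equation}\label{fast}
|f-e^{-\mu y}|\lesssim\frac{e^{-|\mu|y/2}}{c|\mu|},\qquad |e^yAiry[f]|\lesssim\frac{e^{-|\mu|y/2}}{c|\mu|^2}.
\end{equation}
Let $\om_1\in H$ solve $B(\om_1,\chi)=\int(Gf-e^yAiry[f])\chi$. Then $\om_*=f+\om_1$ and $\phi_*=-G\om_*$ solve \eqref{OS}, with $\phi_*(0)=0$ and $\om_*(0)=1$. The no-slip condition becomes $D=0$, where
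\[
D(k,c):=-\phi_*'(0)=\int e^{-ky}\om_* .
\]
As $\int e^{-ky}\om_1=B(S,\om_1)=B(\om_1,S)$, the function $D$ pairs the slow mode with the fast mode:
\begin{equation}\label{pair}
D=\int\phi_sf-\int e^yAiry[f]\,S .
\end{equation}

\begin{proposition}\label{disp}
There is $R_0$ such that the following holds for $R\ge R_0$.
\begin{enumerate}
\item $D(k,c)\ne0$ if $(\al,c)\in Q$ and $2\al\le k\le R$.
\item $D(\al,c)\neq0$ on $\pa Q$, and its winding number along $\pa Q$ is $\pm1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{iml}, $|S(y)|\le y^{1/2}\|S'\|\le(y|\ell|/\kappa)^{1/2}$. Together with \eqref{mu} and \eqref{fast}, this gives
\begin{equation}\label{err}
|\mu|\Big|\int e^yAiry[f]S\Big|\lesssim\frac{|\ell|^{1/2}}{c\kappa^{1/2}|\mu|^{5/2}}\le\frac{|\ell/\mu|^{1/2}}{c^{3/2}|\mu|}=o\big(1+|\ell/\mu|\big).
\end{equation}

Let $k\ge2\al$. Proposition \ref{slow} gives $|GS|\le y\|S\|_{L^1}\lesssim y/c$ and $\ell/\mu=o(1)$. Then \eqref{pair} gives $(\mu+k)D=1+o(1)$, which proves (1).

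Let $k=\al$. We have
\[
GS(y)=\ell\,\frac{\sinh\al y}\al-\int_0^y\frac{\sinh\al(y-z)}\al S(z)\,dz .
\]
The last integral contributes $O(|\ell|^{1/2}\kappa^{-1/2}|\mu|^{-5/2})$ to $\mu D$, which is smaller than the bound in \eqref{err}. Thus $\mu D=1+\ell/\mu+o(1+|\ell/\mu|)$, that is,
\begin{equation}\label{DR}
\frac{\mu}{\ell}D=E+o\Big(\frac1{|\ell|}+\frac1{|\mu|}\Big),\qquad E:=\frac1\ell+\frac1\mu .
\end{equation}
Here $1/\mu=e^{\ii\pi/4}(\al cR)^{-1/2}(1+o(1))$, which is $o(\al)$. Proposition \ref{slow} gives the following on the four sides of $Q$.
\begin{itemize}
\item If $c=\frac34\al$, then $\re E=\frac\al4+o(\al)$. If $c=\frac54\al$, then $\re E=-\frac\al4+o(\al)$.
\item If $\al=R^{-2/11}$, then $L\al^2|\mu|\lesssim LR^{-1/22}$, so $\im E\ge1/(2|\mu|)$.
\item If $\al=R^{-1/7}$, then $\al^2|\mu|\gtrsim R^{1/14}$, so $\im E\le-1/|\mu|$.
\end{itemize}
Hence $E$ has winding number $\pm1$ along $\pa Q$, and $|\ell|^{-1}+|\mu|^{-1}\le5|E|$ there. By \eqref{DR}, $\mu D/\ell$ has the same winding number. Since $\mu/\ell$ is continuous and nonzero on all of $Q$, (2) follows.
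\end{proof}

\begin{lemma}\label{wall}
Every solution $\phi\in H^2(\R_+)$ of \eqref{OS} with $\phi(0)=0$ equals $\om(0)\phi_*$. Moreover, $\re\om_*'(0)<-1$.
\end{lemma}

\begin{proof}
The equation gives $\om\in H^2$, and Kato's inequality gives $(\pa_y^2+\pa_y-k^2)|\om|\ge-Ce^{-y}$. Since $(\pa_y^2+\pa_y-k^2)e^{-y}=-k^2e^{-y}$, the maximum principle yields $\om=O(e^{-y})$. The equation then gives $\om'=O(e^{-y})$. So $\om-\om(0)\om_*$ lies in $H$ and in the kernel of $B$, and it must vanish.

Next, multiply the equation for $\om_*$ by $e^y\bar\om_*$, integrate, and take the imaginary part. This gives
\[
-\re\om_*'(0)=\int e^y(|\om_*'|^2+k^2|\om_*|^2)>\int e^y|\om_*'|^2\ge\Big|\int\om_*'\Big|^2=1.\qedhere
\]
\end{proof}

\section{The linearized CNS system}

Fix $R\ge R_0$. Constants may now depend on $R,\gamma,\la$. In \eqref{steady} write $u=u_0+w$ and $\rho=(1+\gamma\e q)^{1/\gamma}$, so that $q$ is the pressure perturbation. For the Fourier mode $k=n\al$, the linearized system is
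\begin{equation}\label{LC}
\left\{\begin{aligned}
&\mathcal Tw+Re^{-y}(w_2-\e q)\mathbf e_1+\na_kq-\Delta_kw-\la\na_k\dv_kw=f,\\
&\e\mathcal Tq+\dv_kw=g,
\end{aligned}\right.
\end{equation}
where $\na_k=(\ii k,\pa_y)$ and $\mathcal T=\ii kR(U-c)-\pa_y$. The operator $\mathcal T$ with domain $H^1(\R_+)$ is maximal accretive in $L^2$. Indeed, $\re(\mathcal Tq,q)=\frac12|q(0)|^2$, and $\mathcal T+1$ is inverted by integrating from infinity.

\subsection{Non-homogeneous system}
Let $\mathcal V_n=H^1_0(\R_+)^2$ for $n\ge2$, and $\mathcal V_1=\{w\in H^1(\R_+)^2:w_2(0)=0\}$. These spaces carry the norm $\|w\|_k=\|\na_kw\|$. The first equation of \eqref{LC} is understood as
\[
(\na_kw,\na_k\chi)+(\la\dv_kw-q,\dv_k\chi)+\big(\mathcal Tw+Re^{-y}(w_2-\e q)\mathbf e_1,\chi\big)=\langle f,\chi\rangle
\]
for all $\chi\in\mathcal V_n$. Thus for $n=1$ the condition $w_1(0)=0$ is replaced by a natural condition on $w_1'(0)$.

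\begin{proposition}\label{lin}
Let $\e>0$ be small, $(\al,c)\in Q$ and $n\ge1$. For $f\in\mathcal V_n'$ and $g\in L^2$, the system \eqref{LC} has a unique solution $(w,q)\in\mathcal V_n\times H^1$. It satisfies
\[
\|w\|_k+\|q\|+\e\|\mathcal Tq\|\le C(\|f\|_{\mathcal V_n'}+\|g\|),
\]
with $C$ independent of $\e,n,\al,c$.
\end{proposition}

\begin{proof}
Test with $\chi=(-\ii,1)\int_0^ye^{-k(y-z)}q(z)\,dz$. This field lies in $H^1_0$, with $\dv_k\chi=q$ and $\|\chi\|_k=\sqrt2\|q\|$. For small $\e$ we get $\|q\|\lesssim\|f\|_{\mathcal V_n'}+\|w\|_k$. Next test with $w$, and use the second equation and the accretivity of $\mathcal T$:
\begin{equation}\label{en}
\|w\|_k^2\le R\|e^{-y/2}w\|^2+\e R\|q\|\|w\|+|\langle f,w\rangle|+\|q\|\|g\|.
\end{equation}
Consequently
\[
\|w\|_k+\|q\|+\e\|\mathcal Tq\|\lesssim\|f\|_{\mathcal V_n'}+\|g\|+\|e^{-y/2}w\| .
\]
For large $k$ the last term is absorbed.

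Suppose the estimate fails for one of the remaining values of $n$. Then there are $\e_j\to0$, $(\al_j,c_j)\to(\al,c)$, and solutions with $\|e^{-y/2}w^j\|=1$ whose data tend to zero. By compactness, a weak limit is a solution $w\ne0$ of the homogeneous system with $\e=0$. By \eqref{en}, $k^2\le R$. Write $w=(\phi',-\ii k\phi)$. Lemma \ref{wall} gives $\phi=w_1'(0)\phi_*$. If $n=1$, the natural condition is $w_1'(0)=0$. If $n\ge2$, then $0=w_1(0)=-w_1'(0)D(k,c)$, and $D(k,c)\ne0$. In both cases $w=0$, a contradiction.

For existence, first omit the term $Re^{-y}(w_2-\e q)\mathbf e_1$. The Lax--Milgram lemma determines $w$ from $(q,f)$. For $f=0$ it gives $\dv_kw=\mathcal Kq$, where $\mathcal K$ is bounded on $L^2$ and
\[
\re(\mathcal Kq,q)\ge\|w\|_k^2\ge\theta_0\|q\|^2 .
\]
Hence $\e\mathcal T+\mathcal K$ is invertible, and so is the simplified system. The omitted term is compact from $\mathcal V_n\times H^1$ to $\mathcal V_n'$. The Fredholm alternative completes the proof.
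\end{proof}

\subsection{Homogeneous system}
Let $(w^\e,q^\e)$ be the solution for $n=1$, $g=0$ and $\langle f,\chi\rangle=-\bar\chi_1(0)$. It solves the homogeneous equations in $y>0$, with $w_2^\e(0)=0$ and $\pa_yw_1^\e(0)=1$. Define
\[
D_\e(\al,c)=-w^\e_1(0),\qquad b=\frac{1-\e}{(1+\la)\e},
\]
and
\[
\Gamma_\e(\al,c)=\int_0^\infty e^{-by}\Big[(1-\e)\re(q^\e\bar w^\e_2)+\frac{\gamma-1}2\e|q^\e|^2+|w_2^\e|^2\Big]dy .
\]

\begin{proposition}\label{hom}
There is $\e_0(R)\in(0,1)$ such that for $0<\e<\e_0$, the function $D_\e$ does not vanish on $\pa Q$ and has winding number $\pm1$. Moreover, $\Gamma_\e>0$ at every zero of $D_\e$ in $Q$.
\end{proposition}

\begin{proof}
We drop the superscript $\e$. By Proposition \ref{lin}, $(w,q)$ is bounded in $H^1\times L^2$. The effective viscous flux $F=q-(1+\la)\dv_\al w$ satisfies
\[
F'=-\mathcal Tw_2-\ii\al w_1'-\al^2w_2,\qquad q+(1+\la)\e\mathcal Tq=F .
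\]
The first identity bounds $F$ in $H^1$. Differentiating the second gives
\[
q'+(1+\la)\e\mathcal Tq'=F'-\ii(1+\la)\e\al Re^{-y}q .
\]
By accretivity, $q$ is bounded in $H^1$ uniformly in $\e$.

Let $\e_j\to0$ and $(\al_j,c_j)\to(\al,c)$. By Lemma \ref{wall}, $(w,q)$ converges weakly in $H^1$ to the incompressible solution with stream function $\phi_*$. Call its pressure $q_*$. The values at $y=0$ converge. Hence $D_\e\to D$ uniformly on $Q$, and the first claim follows from Proposition \ref{disp}.

If $D(\al,c)=0$, the tangential momentum equation at $y=0$ reads $\ii\al q_*(0)=\om_*'(0)+1$. This is nonzero by Lemma \ref{wall}. Therefore $|q(0)|\ge\theta_0$ at all zeros of $D_\e$, for all small $\e$.

At such a zero $w(0)=0$, so $|w_1(y)|+|q(y)-q(0)|\lesssim y^{1/2}$. Integrating
\[
w_2'=-\ii\al w_1+\e q'-\ii\e\al R(U-c)q
\]
gives $|w_2|\lesssim y^{3/2}+\e y^{1/2}+\e y$. Since $b\sim1/\e$, we conclude that
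\[
\Gamma_\e=\tfrac12(\gamma-1)(1+\la)\e^2|q(0)|^2+O(\e^{5/2})>0.\qedhere
\]
\end{proof}

\section{The nonlinear T-S layer}

The next definition lists the properties that will be used in the gluing argument.

\begin{definition}\label{adm}
A smooth steady solution $(\rho,u)$, periodic in $x$ and defined for $y\ge0$ or for $y\in\R$, is an \emph{admissible profile} if:
\begin{enumerate}
\item $\inf\rho>0$ and $\sup u_2<0$;
\item for some $\eta>0$, all its derivatives of positive order are $O(e^{-\eta|y|})$;
\item there is a vector field $Z$, periodic in $x$ and bounded with all derivatives, which is tangent to the boundary, commutes with $u\cdot\na$, and satisfies $\inf|\det(Z,u)|>0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{layer}
Let $R_*\ge R_0$ and $0<\e_*<\e_0(R_*)$. There are $d_0,C>0$ with the following property. For $(R,\e)$ near $(R_*,\e_*)$ and $0<d<d_0$, there are $\al,c>0$ and an admissible profile of period $2\pi/\al$ that solves \eqref{steady}--\eqref{bc}. It satisfies $|\rho-1|+|u-u_0|\le C\sqrt d$.
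\end{proposition}

The proof occupies the rest of this section. The set $Q$ is the one attached to $R_*$.

\subsection{Streamline coordinates}
We regard $(w,q)$ as functions of $(X,Y)\in\T\times\R_+$. Define
\[
\xi_2=-\int_0^Yw_2\,dY',\qquad \xi_1=-\int_0^Y\big[w_1+Re^{-Y'}(1-e^{-\xi_2})\big]dY',
\]
and
\[
(x,y)=\Phi(X,Y)=\Big(\frac X\al-R\int_0^Y(U-c)\,dY'+\xi_1,\ Y+\xi_2\Big).
\]
Then $-\pa_Y\Phi=u_0(y)+w=u$, so that $u\cdot\na=-\pa_Y$. Let $J=\al\det D\Phi$ and $\na^\xi=(D\Phi)^{-T}\na_{X,Y}$. For $a\in\R$ we solve the relaxed problem
\begin{align}
&-\e\pa_Yq+(1+\gamma\e q)\dv^\xi w=0,\label{N1}\\
&\iint J\big\{\na^\xi w:\na^\xi\chi+(\la\dv^\xi w-q)\dv^\xi\chi+\mathcal I\cdot\chi\big\}\,dXdY\label{N2}\\
&\hspace{5cm}=-a\int_\T\chi_1(X,0)\cos X\,dX,\nonumber
\end{align}
where
\[
\mathcal I=-\rho\,\pa_Yw+Re^{-y}(\rho w_2+1-\rho)\mathbf e_1,\qquad\rho=(1+\gamma\e q)^{1/\gamma}.
\]
The test fields $\chi$ are smooth with bounded support. They satisfy $\chi_2(\cdot,0)=0$ and $\chi_1(\cdot,0)\in\mathcal M:=\operatorname{span}\{\cos X,\sin X\}$. In $Y>0$, \eqref{N1}--\eqref{N2} is the system \eqref{steady} written in the new variables.

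For small $\eta\in(0,1)$ let $\mathbb L=e^{-\eta Y}L^2(\R_+;H^1(\T))$, and let
\[
\mathbb X=\big\{(w,q):\ w,\na_{X,Y}w,q,\pa_Yq\in\mathbb L,\ \ w_1(\cdot,0)\in\mathcal M,\ \ w_2(\cdot,0)\text{ is constant}\big\}.
\]
Let $\mathbb Y$ consist of the pairs $(f,g)$, where $g\in\mathbb L$ and $f$ is a functional
\[
\chi\mapsto\iint (f_0\cdot\chi+f_1\cdot\pa_X\chi+f_2\cdot\pa_Y\chi),\qquad f_j\in\mathbb L,
\]
with the quotient norm. The right-hand side of \eqref{N2} has this form, since $\chi_1(X,0)=-\int\pa_Y(e^{-Y}\chi_1)\,dY$.

The Banach algebra $L^\infty(\R_+;H^1(\T))$ acts on $\mathbb L$ by multiplication. The functions $w,q,\xi,\na_{X,Y}\xi$ belong to this algebra and depend smoothly on $(w,q)\in\mathbb X$. Hence the left-hand sides of \eqref{N1}--\eqref{N2} define a smooth map from a neighborhood of $0\in\mathbb X$ to $\mathbb Y$. It is also smooth in $(\al,c,R,\e)$. For small $(w,q)$, $\Phi$ is a bi-Lipschitz map of the half-plane onto itself.

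We claim that the derivative of this map at $0$ is invertible. At $\xi=0$ we have $e^{\ii nX}=e^{\ii kx}\exp(\ii kR\int_0^y(U-c))$. So in each Fourier mode the derivative is \eqref{LC}, up to a unimodular factor, with uniformly equivalent norms.

For $n\ne0$ we use Proposition \ref{lin} and complex conjugation. The weight $e^{\eta Y}$ changes the operator by $O(\eta)$ uniformly in $n$, which is harmless for small $\eta$. For $n=0$ the equations are
\begin{gather*}
-(1+\la)w_2''-w_2'+q'=f^{(2)},\qquad w_2'-\e q'=g,\\
-w_1''-w_1'+Re^{-Y}(w_2-\e q)=f^{(1)},\qquad w_1(0)=0 .
\end{gather*}
Integration from infinity is bounded on $e^{-\eta Y}L^2$. Applied to the first line, it determines $w_2-\e q\in e^{-\eta Y}H^1$ and $w_2'-bw_2\in e^{-\eta Y}L^2$. Since $b>0$, this fixes $w_2,q\in e^{-\eta Y}H^1$ with no condition at $Y=0$. The second line then determines $w_1'+w_1$, and hence $w_1$, because $\eta<1$. This proves the claim at $(R_*,\e_*)$, and therefore nearby.

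By the implicit function theorem, for small $|a|$ there is a unique small solution, and it is smooth in all parameters. In the variables $(x,y)$,
\begin{equation}\label{exp}
(w,q)=a\re\big(e^{\ii\al x}(w^\e,q^\e)\big)+o(a)\quad\text{in }L^\infty,
\end{equation}
uniformly in the other parameters.

If $\cos X$ is replaced by $\cos(X+X_0)$, the solution is translated by $X_0$, and it depends smoothly on $X_0$. Hence $\pa_X^j(w,q)\in\mathbb X$ for all $j$. Equation \eqref{N1} can be solved for $\pa_Yq$. Equation \eqref{N2} can be solved for $\pa_Y^2w$, whose coefficient $J(|\na^\xi Y|^2I+\la\na^\xi Y\otimes\na^\xi Y)$ is invertible. By induction on the number of $Y$-derivatives, all derivatives of $(w,q)$ lie in $\mathbb L$. The solution is thus an admissible profile, with $Z=\Phi_*\pa_X$.

\subsection{The mass flux}
Define $\mathsf d=-w_2(\cdot,0)$, and define $\mathcal D\in\mathbb C$ by
\[
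w_1(X,0)=-a\re(\mathcal De^{\ii X}).
\]
Both are continuous functions of $(a,\al,c,R,\e)$. At $a=0$ we have $\mathsf d=0$ and $\mathcal D=D_\e$. The condition \eqref{bc} holds if $\mathcal D=0$ and $\mathsf d=d$.

Return to the variables $(x,y)$, and let $\langle\cdot\rangle$ denote the mean in $x$. Put $r=\rho-1$. Then
\[
\e q=r+\Theta(r),\qquad \Theta(r)=\frac{(1+r)^\gamma-1}\gamma-r=\frac{\gamma-1}2r^2+O(r^3).
\]
The mean fluxes of mass and of normal momentum are independent of $y$:
\[
\langle\rho u_2\rangle=-1,\qquad \langle\rho u_2^2+q-(1+\la)\pa_yu_2\rangle=1 .
\]
Since $u_2=w_2-1$, these identities give
\[
\langle r\rangle=\langle w_2\rangle+\langle rw_2\rangle,\qquad (1+\la)\langle w_2\rangle'=\langle q\rangle-\langle r\rangle+\langle\rho w_2^2\rangle .
\]
Eliminate $\langle q\rangle$ and $\langle r\rangle$, and integrate against $e^{-by}$. We obtain
\begin{equation}\label{defect}
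\mathsf d=\frac1{1+\la}\int_0^\infty e^{-by}\Big\langle\frac{1-\e}\e\,rw_2+\frac{\Theta(r)}\e+\rho w_2^2\Big\rangle dy .
\end{equation}
Inserting \eqref{exp} yields
\[
\mathsf d=\frac{a^2}{2(1+\la)}\Gamma_\e(\al,c)+o(a^2).
\]

By Proposition \ref{hom} and compactness, there is $a_0>0$ such that two facts hold for $0\le a\le a_0$ and $(R,\e)$ near $(R_*,\e_*)$. First, $\mathcal D$ does not vanish on $\pa Q$, and its winding number is $\pm1$. Second, $\mathsf d\ge\theta_0a^2$ at every zero of $\mathcal D$.

Let $0<d<d_0:=\theta_0a_0^2$. The homotopy
\[
\big(\mathcal D,\ (1-\tau)(\mathsf d-d)+\tau(a-a_0/2)\big),\qquad0\le\tau\le1,
\]
has no zero on the boundary of $[0,a_0]\times Q$. At $\tau=1$ its Brouwer degree is $\pm1$. Hence $(\mathcal D,\mathsf d-d)$ has a zero. At this zero $a\lesssim\sqrt d$, and Proposition \ref{layer} is proved. \qed

\section{The linearized evolution system}

Set $\nu=1$ and $\mathcal L=\Delta+\la\na\dv$, and let $\Psi'(\rho)=P'(\rho)/\rho$. We write the equations in \eqref{NS} as $\pa_tW+\mathcal N(W)=0$, where
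\[
\mathcal N(W)=\big(u\cdot\na\rho+\rho\dv u,\ \ u\cdot\na u+\na\Psi(\rho)-\rho^{-1}\mathcal Lu\big).
\]
The derivative of $\mathcal N$ at $W=(\rho,u)$ acts on $\dot W=(r,w)$ by
\[
\mathcal A[W]\dot W=\begin{pmatrix}u\cdot\na r+\rho\dv w+w\cdot\na\rho+r\dv u\\
u\cdot\na w+w\cdot\na u+\na(\Psi'(\rho)r)-\rho^{-1}\mathcal Lw+\rho^{-2}r\mathcal Lu\end{pmatrix}.
\]
From now on $\langle y\rangle=(1+y^2)^{1/2}$.

\begin{proposition}\label{inverse}
Let $W$ be an admissible profile on the cylinder or half-cylinder $\Sigma$. For every $\beta>0$ outside a countable set, and all sufficiently small $\vartheta>0$, there is a linear map $F\mapsto\dot W=\mathcal GF$ such that
\[
(\pa_t+\mathcal A[W])\dot W=F\ \text{ on }\R\times\Sigma,\qquad w|_{\pa\Sigma}=0 .
\]
For each $k$ there is $k'$ such that
\[
\|e^{-\beta t+\vartheta\langle y\rangle}\dot W\|_{H^k(\R\times\Sigma)}\le C_k\|e^{-\beta t+\vartheta\langle y\rangle}F\|_{H^{k'}(\R\times\Sigma)}.
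\]
\end{proposition}

The map $\mathcal G$ need not be causal. This is why no spectral assumption is needed.

\begin{proof}
Write $\mathcal A=\mathcal A[W]$, $\mathcal H=L^2\times H_0^1$ and $\mathcal H'=L^2\times H^{-1}$. We regard $z+\mathcal A$ as a map from $\{\dot W\in\mathcal H:u\cdot\na r\in L^2\}$ to $\mathcal H'$.

\smallskip
\noindent\textbf{Step 1. Energy estimate.} We use a weight of Goodman's type \cite{Go}. Let $\psi(y)=M\int_0^ye^{-\eta|y'|}dy'$, which is bounded. Pair $(z+\mathcal A)\dot W$ with $\mathcal S\dot W=e^\psi(\Psi'(\rho)r,\rho w)$. Since $u_2\le-\theta_0$, the boundary term has a good sign, and
\[
\re\int e^\psi\Psi'(\rho)\,\bar r\,(u\cdot\na r+r\dv u)\ge(\theta_0M-C)\int e^{\psi-\eta|y|}|r|^2 ,
\]
with $C$ independent of $M$. The leading coupling terms cancel after integration by parts. The remaining terms that contain both $r$ and $w$ are bounded by $C(1+M)\int e^{\psi-\eta|y|}|r||w|$. The other terms are at least $\frac12\int e^\psi|\na w|^2-C_M\int e^{-\eta|y|}|w|^2$. Fixing $M$ large, we find for $\re z>0$ that
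\begin{equation}\label{gard}
\re\big((z+\mathcal A)\dot W,\mathcal S\dot W\big)\ge\theta_0\big(\re z\,\|\dot W\|^2+\|\na w\|^2\big)-C\int e^{-\eta|y|}|w|^2 .
\end{equation}

\noindent\textbf{Step 2. Resolvent.} Let $\mathcal A_0\dot W=\mathcal A\dot W+(0,C_1e^{-\eta|y|}w)$. For large $C_1$, the operator $\mathcal A_0$ satisfies \eqref{gard} without the last term.

Both $z+\mathcal A$ and $z+\mathcal A_0$ are invertible for large real $z$. To see this, eliminate $w$ by the Lax--Milgram lemma. What remains is $z+u\cdot\na$ plus an operator that is bounded on $L^2$ uniformly in $z$. Backward trajectories of $u$ never leave $\Sigma$, so $z+u\cdot\na$ has an inverse of norm $O(1/z)$.

By the method of continuity, $z+\mathcal A_0$ is invertible for all $\re z>0$. The difference $\mathcal A-\mathcal A_0$ is compact from $\mathcal H$ to $\mathcal H'$. By the analytic Fredholm theorem, $z+\mathcal A$ is invertible for $\re z>0$ outside a discrete set. Choose $\beta$ so that the line $\re z=\beta$ avoids this set. On this line, if $(z+\mathcal A)\dot W=F$, then \eqref{gard} and the equation for $w$ give
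\[
\|\dot W\|_{\mathcal H}\lesssim\|F\|_{\mathcal H'}+\|w\|,\qquad |z|\,\|w\|_{H^{-1}}\lesssim\|F\|_{\mathcal H'}+\|\dot W\|_{\mathcal H}.
\]
Since $\|w\|^2\le\|w\|_{H^{-1}}\|w\|_{H^1}$, the term $\|w\|$ is absorbed for large $|z|$. Hence $(z+\mathcal A)^{-1}:\mathcal H'\to\mathcal H$ is bounded uniformly on the line.

\smallskip
\noindent\textbf{Step 3. Weights and regularity.} The operator $\mathcal A_\vartheta=e^{\vartheta\langle y\rangle}\mathcal Ae^{-\vartheta\langle y\rangle}$ differs from $\mathcal A$ by a map of norm $O(\vartheta)$ from $\mathcal H$ to $\mathcal H'$. For small $\vartheta$ it has the same resolvent bound. By Plancherel's theorem, the equation
\[
(\pa_t+\beta+\mathcal A_\vartheta)\dot W=F
\]
has a unique solution in $L^2(\R;\mathcal H)$ for each $F\in L^2(\R;\mathcal H')$, and the solution operator is bounded.

The field $\pa_t$ commutes with this equation. Since $[Z,u\cdot\na]=0$, all iterated commutators of $Z$ with $\mathcal A_\vartheta$ are bounded from $\mathcal H$ to $\mathcal H'$. Difference quotients in $t$ and along the flow of $Z$ therefore bound every $\pa_t^iZ^j\dot W$ in $L^2(\R;\mathcal H)$.

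The first equation expresses $u\cdot\na r$ through $\pa_tr,r,\na w,w,F$. By ellipticity, the second expresses $(u\cdot\na)^2w$ through $\pa_tw,\na Zw,\na w,w,\na r,r,F$. The fields $Z$ and $u$ form a frame. Induction on the number of derivatives $u\cdot\na$ now gives the $H^k$ bounds. Conjugating back by $e^{\beta t-\vartheta\langle y\rangle}$ defines $\mathcal G$.
\end{proof}

\section{The shock wave and the inviscid limit}

Let $V<V_0:=1/R_0$, and let $m$ satisfy $m^2V^2<\e_0(1/V)$. As $s\to0$, the parameters \eqref{par} tend to $(1/V,m^2V^2,0)$. So for small $s$, Proposition \ref{layer} applies, and $\sigma>0$. Fix such an $s$.

We undo the scaling of Section 2, keep $\nu=1$, and work in the frame that moves along the wall with speed $c$. The symbols $W_\pm$ now denote the end states in this frame. We have an admissible profile $W_L$, of some period $l_0$, on $\Sigma=(\R/l_0\mathbb Z)\times\R_+$. It tends to $W_-$ as $y\to\infty$, and its velocity on the wall is $(-c,-V)$.

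Next we recall the viscous shock. Let $j=V+\sigma$, and take $u_1=1-c$, $\rho=1/\mathsf v$ and $u_2=\sigma-j\mathsf v$, where $\mathsf v$ is a function of $y-\sigma t$. The equations reduce to
\[
(1+\la)j\mathsf v'=-\big[j^2(\mathsf v-1)+P(1/\mathsf v)-P(1)\big].
\]
The bracket is strictly convex in $\mathsf v$, and by \eqref{RH} it vanishes at $1/\rho_-$ and at $1$. So there is a monotone solution joining these values at an exponential rate. Let $W_S$ be this travelling wave, centered at
\[
y_s(t)=\Lambda+\sigma t .
\]
In its own frame it is an admissible profile with $Z=\pa_x$, since $u_2-\sigma=-j\mathsf v<0$. Let $\eta$ be a common decay rate for the two profiles.

Let $\chi$ be smooth and monotone, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$. Define
\[
W^{(0)}=\big(1-\chi(y-\Lambda/2)\big)W_L+\chi(y-\Lambda/2)W_S .
\]

\begin{proposition}\label{glue}
For every $K\ge1$ there is $\Lambda_K$ such that the following holds for $\Lambda\ge\Lambda_K$. There is a strong solution $W$ of $\pa_tW+\mathcal N(W)=0$ on $[0,K\Lambda]\times\Sigma$, with $u|_{y=0}=(-c,-V)$ and
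\[
\sup_{0\le t\le K\Lambda}\|W(t)-W^{(0)}(t)\|_{H^2(\Sigma)}\le e^{-\eta\Lambda/10}.
\]
\end{proposition}

\begin{proof}
Choose $\beta\le\eta/(8K)$ and then $\vartheta\le\eta/4$ so that Proposition \ref{inverse} applies to both profiles. Denote the two inverses by $\mathcal G_L$ and $\mathcal G_S$. On $I\times\Sigma$, $I=(-2,K\Lambda)$, set
\[
\varpi_L=e^{\beta t-\vartheta\langle y\rangle},\qquad\varpi_S=e^{\beta t-\vartheta\langle y-y_s(t)\rangle},\qquad\varpi=\varpi_L+\varpi_S,
\]
and $[F]_k=\|F/\varpi\|_{H^k(I\times\Sigma)}$. Constants below are independent of $\Lambda$. Note that $\varpi\lesssim e^{\eta\Lambda/8}$.

\smallskip
\noindent\textbf{Step 1. An approximate inverse.} Given $F$, put $F_S=\chi(y-y_s/2)F$ and $F_L=F-F_S$. We have $\varpi\sim\varpi_L$ on the support of $F_L$, and $\varpi\sim\varpi_S$ on the support of $F_S$. Extend $F_S$ by zero to $y<0$. Then extend each piece to all $t\in\R$, in the frame of its profile, by a Sobolev extension operator. Define
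\[
\mathcal GF=\mathcal G_LF_L+\chi(y-2)\,\mathcal G_SF_S .
\]
Its velocity vanishes on the wall, and $[\mathcal GF]_k\lesssim[F]_{k'}$. The error $(\pa_t+\mathcal A[W^{(0)}])\mathcal GF-F$ equals
\begin{multline*}
\big(\mathcal A[W^{(0)}]-\mathcal A[W_L]\big)\mathcal G_LF_L+\big(\mathcal A[W^{(0)}]-\mathcal A[W_S]\big)\chi(y-2)\mathcal G_SF_S\\
+\big[\mathcal A[W_S],\chi(y-2)\big]\mathcal G_SF_S .
\end{multline*}
For the first term, $W^{(0)}-W_L=O(e^{-\eta\Lambda/4})$ with all derivatives when $y\le3y_s/4$, while $\varpi_L/\varpi\lesssim e^{-\vartheta\Lambda/2}$ when $y\ge3y_s/4$. For the other two, $W^{(0)}-W_S=O(e^{-\eta\Lambda/4})$ with all derivatives when $y\ge\Lambda/4$, while $\varpi_S/\varpi\lesssim e^{-\vartheta\Lambda/2}$ when $y\le\Lambda/4$. Therefore, with a larger $k'$,
\begin{equation}\label{param}
\big[(\pa_t+\mathcal A[W^{(0)}])\mathcal GF-F\big]_k\lesssim e^{-\vartheta\Lambda/2}[F]_{k'} .
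\end{equation}

\noindent\textbf{Step 2. Iteration.} Define
\[
F^{(i)}=\pa_tW^{(i)}+\mathcal N(W^{(i)}),\qquad W^{(i+1)}=W^{(i)}-\mathcal GF^{(i)} .
\]
We claim that for all $i$ and $k$, and for large $\Lambda$,
\begin{equation}\label{iter}
[F^{(i)}]_k\le C_{i,k}e^{-\eta\Lambda/4-i\vartheta\Lambda/2},\qquad [W^{(i)}-W^{(0)}]_k\le C_{i,k}e^{-\eta\Lambda/4}.
\end{equation}
The function $F^{(0)}$ is supported in $|y-\Lambda/2|\le1$ and is $O(e^{-\eta\Lambda/2})$ with all derivatives. This proves the case $i=0$.

Assume \eqref{iter} for $i$. The second bound for $i+1$ is immediate. By Sobolev embedding, $W_\tau=W^{(i)}-\tau\mathcal GF^{(i)}$ differs from $W^{(0)}$ by $O(e^{-\eta\Lambda/8})$ with all derivatives, for $0\le\tau\le1$. Now
\[
F^{(i+1)}=F^{(i)}-(\pa_t+\mathcal A[W^{(0)}])\mathcal GF^{(i)}-\int_0^1\big(\mathcal A[W_\tau]-\mathcal A[W^{(0)}]\big)\mathcal GF^{(i)}d\tau .
\]
By \eqref{param}, $[F^{(i+1)}]_k\lesssim(e^{-\vartheta\Lambda/2}+e^{-\eta\Lambda/8})[F^{(i)}]_{k'}$. Since $\vartheta\le\eta/4$, the induction closes.

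\smallskip
\noindent\textbf{Step 3. The exact solution.} Following Grenier \cite{Gr}, we stop the iteration once the residual is small enough to beat a crude energy estimate. For each fixed $i$ and large $\Lambda$, the $C^4$ norm of $W^{(i)}$ and the lower bound of its density are controlled independently of $i$ and $\Lambda$. Let $C_*$ be the corresponding constant in Lemma \ref{crude}. Fix $i$ with $i\vartheta/2\ge C_*K+\eta$.

Apply Lemma \ref{crude} with $W^a=W^{(i)}$, $T=K\Lambda$ and $F=-\chi(4t+1)F^{(i)}$. By \eqref{iter}, $\|F\|_{H^2}\lesssim e^{-i\vartheta\Lambda/2}$. We obtain $\dot W$ with $\sup_t\|\dot W\|_{H^2}\lesssim e^{-\eta\Lambda}$. Since $\chi(4t+1)=1$ for $t\ge0$, the function $W=W^{(i)}+\dot W$ solves the unforced system for $t\ge0$. Finally, \eqref{iter} gives $\sup_t\|W^{(i)}-W^{(0)}\|_{H^2}\lesssim e^{-\eta\Lambda/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
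Let $\nu_n=2\pi/(nl_0)$. Choose $K_n\to\infty$ so slowly that, for large $n$,
\[
\Lambda_n:=K_n^{-1/2}\nu_n^{-1}\ge\max(\Lambda_{K_n},K_n).
\]
Let $W$ be given by Proposition \ref{glue} with $(K,\Lambda)=(K_n,\Lambda_n)$. We return to the frame of the wall by setting
\[
W^n(t,x,y)=W\Big(\frac t{\nu_n},\frac{x-ct}{\nu_n},\frac y{\nu_n}\Big)+(0,c,0).
\]
This function is $2\pi$-periodic in $x$. It solves \eqref{NS} with $\nu=\nu_n$ up to the time $T_n=K_n^{1/2}$.

The contribution of $W-W^{(0)}$ tends to zero in $L^2\cap L^\infty$, uniformly in time. The contribution of $W^{(0)}$ is bounded, and it has two transition layers of width $O(\nu_n)$ with exponential tails. One lies at the wall. The other lies at $y=\sigma t+K_n^{-1/2}$ and separates $W_-$ from $W_+$. Hence
\[
\sup_{0\le t\le T_n}\|W^n(t)-W^s(t)\|_{L^p}\lesssim\big(K_n^{-1/2}+\nu_n\big)^{1/p}+o(1).
\]
Since $W^s(0)=W_+$, this proves \eqref{conv}. The $L^\infty$ bound holds for large $n$ by Proposition \ref{layer}, because $d\sim s$ and the shock has amplitude $O(s)$.
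\end{proof}

\appendix
\section{A crude stability estimate}

We use the standard local theory for the outflow problem, due to Kagei and Kawashima \cite{KK}. In two dimensions it reads as follows. An $H^2$ perturbation with positive density, whose velocity vanishes on the wall, generates a unique solution with $(r,w)\in C_tH^2$, $w\in L_t^2H^3$ and $\pa_tw\in L^2_tH^1$. The solution continues as long as its $H^2$ norm stays bounded and its density stays away from zero. Periodicity in $x$ and a smooth source require no change in the proof.

\begin{lemma}\label{crude}
Let $T\ge0$. Let $W^a=(\rho^a,u^a)$ be smooth on $[-1,T]\times\Sigma$ with bounded derivatives, and assume $\inf\rho^a>0$ and $u_2^a|_{y=0}=-V$. There is $C_*$, which depends on $W^a$ only through $\inf\rho^a$ and $\|W^a\|_{C^4}$, with the following property. Suppose that $F\in H^\infty((-1,T)\times\Sigma)$ vanishes near $t=-1$ and that $\|F\|_{H^2}\le e^{-C_*(T+2)}$. Then the problem
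\[
\pa_t\dot W+\mathcal N(W^a+\dot W)-\mathcal N(W^a)=F,\qquad\dot W(-1)=0,\qquad w|_{y=0}=0
\]
has a solution $\dot W=(r,w)$ on $[-1,T]$, and $\sup_t\|\dot W\|_{H^2}\le e^{C_*(T+2)}\|F\|_{H^2}$.
\end{lemma}

\begin{proof}
With $(\rho,u)=W^a+\dot W$ and $F=(F_0,F_1)$, the equations are
\begin{align*}
r_t+u\cdot\na r&=-\rho\dv w-w\cdot\na\rho^a-r\dv u^a+F_0,\\
\rho w_t-\mathcal Lw&=-\rho\big[u\cdot\na w+w\cdot\na u^a+\na(\Psi(\rho)-\Psi(\rho^a))-F_1\big]-\frac r{\rho^a}\mathcal Lu^a .
\end{align*}
Assume $\|\dot W\|_{H^2}\le\delta_0$, where $\delta_0\le1$ is so small that $\rho\ge\frac12\inf\rho^a$. Put
\[
E=\|r\|_{H^2}^2+\|w\|_{H^1}^2+\|\sqrt\rho\,w_t\|^2,\qquad \mathsf f=\|F(t)\|_{H^2}+\|F_t(t)\| .
\]
Elliptic regularity for $\mathcal L$ and the first equation give
\[
\|w\|_{H^2}+\|r_t\|_{H^1}\lesssim E^{1/2}+\|F(t)\|_{H^1},\qquad \|w\|_{H^3}\lesssim\|\na w_t\|+E^{1/2}+\mathsf f,
\]
and also $\|r_t\|_{H^1}\lesssim1$.

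In the $H^2$ estimate for the transport equation, the boundary terms have a good sign because $u_2=-V$ on the wall. Thus
\[
\frac d{dt}\big(\|r\|_{H^2}^2+\|w\|_{H^1}^2\big)\lesssim E+E^{1/2}\big(\|\na w_t\|+\mathsf f\big).
\]
Differentiate the second equation in $t$ and test with $w_t$. Using $\|w_t\|_{L^4}^2\lesssim\|w_t\|\|w_t\|_{H^1}$, we get
\[
\frac d{dt}\|\sqrt\rho\,w_t\|^2+\|\na w_t\|^2\lesssim E+\mathsf f^2 .
\]
Adding the two inequalities gives $E'\lesssim E+\mathsf f^2$, with $E(-1)=0$. By Gronwall's lemma, $\|\dot W(t)\|_{H^2}\le Ce^{C(T+1)}\|F\|_{H^2}$. For large $C_*$ this is at most $\delta_0/2$. The assumption therefore persists, and the solution continues up to $T$.
\end{proof}

\end{document}
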